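# Negative-energy traveling waves for the mass-critical fractional NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the mass-critical nonlinear Schrödinger equation, finite variance and negative energy force blow-up. We show that this is false for fractional dispersion of every order $1<s<2$ in every dimension $d\ge3$: there are traveling waves with finite variance and negative energy. They move against their own momentum. On the line we prove, for every $1<s<2$, that even data with negative energy and less than twice the ground state mass blow up in finite time.

## 1. Introduction

We consider
$$i\partial_tu=|D|^su-|u|^{p-1}u,\qquad x\in\mathbb R^d,\quad 1<s<2,\quad p=1+\tfrac{2s}d. \tag{1.1}$$
Fix a coordinate $z$, with unit vector $e_z$. The mass, energy and momentum
$$M=\|u\|_2^2,\qquad E=\tfrac12\||D|^{s/2}u\|_2^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1},\qquad P=\operatorname{Im}\int\bar u\,\partial_zu$$
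are conserved. Let $Q>0$ be the ground state, $|D|^sQ+Q=Q^p$. A basic question about (1.1) is whether negative energy forces blow-up.

### Previous results

For $s=2$, negative energy implies finite-time blow-up for data of finite variance [G], and for all $H^1$ data if $d=1$ [OT]. In every dimension it implies that the solution is unbounded in $H^1$ [N]. For $s<2$ the following is known.

- For radial solutions with $d\ge2$ and $E<0$, Boulenger, Himmelsbach and Lenzmann [BHL] proved blow-up in finite or infinite time. Nguyen and Dinh [ND] recently proved that the time is finite. The alternative of [BHL] was extended to cylindrical symmetry in [GRZ].
- For $d=1$, Lan [La] proved finite-time blow-up when $E<0$, $s$ is close to $2$, and the mass is slightly above $M(Q)$. See [P] for $s=1$, and [Z] for special two-bubble blow-up solutions.
- Naumkin and Raphaël [NR] constructed traveling waves on the line with every mass below $M(Q)$. These have positive energy, by the sharp Gagliardo–Nirenberg inequality.

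### New results

**Theorem 1.** *Let $d\ge3$ and $1<s<2$. There is $v_0>0$ such that for every $v\in[-v_0,v_0]$, equation (1.1) has a solution $e^{it}u_v(x-vte_z)$ with $u_v\in H^{1+s}\cap L^1\cap L^\infty$, $|x|u_v\in L^2$, and*
$$P(u_v)>0,\qquad E(u_v)=\frac{vP(u_v)}{2s}.$$
*In particular, for $v<0$ this is a global solution of finite variance and negative energy whose $H^{1+s}$ and $L^q$ norms are constant in time.*

So the symmetry assumption in [BHL, ND] cannot be removed when $d\ge3$, however close $s$ is to $2$. For $v=0$ we obtain a standing wave with nonzero momentum.

Theorem 1 also disproves the assertion in [D, Proposition 1.5 of the arXiv version] that every negative-energy solution, radial or not, blows up in finite or infinite time. That paper uses a localized virial estimate and a bound on the exterior mass. These cannot exclude a traveling wave. Along one, the virial $\operatorname{Im}\int\bar u\,x\cdot\nabla u$ has derivative $vP=2sE$, exactly as the virial law requires, whatever the sign of $E$. For $s=2$ the contradiction comes from the further fact that the virial is a positive multiple of the derivative of the variance. This fails for $s<2$.

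Our second result concerns the equation of [NR].

**Theorem 2.** *Let $d=1$ and $1<s<2$. Let $u_0\in H^{s/2}(\mathbb R)$ be even, with $E(u_0)<0$ and $M(u_0)<2M(Q)$. Then the solution blows up in finite time in both time directions. Its lifespan is at most $C/|E(u_0)|$, where $C$ depends only on $s$ and $M(u_0)$.*

This applies to $(1+\epsilon)Q$, so on the line the ground state is unstable by finite-time blow-up for all $1<s<2$.

The waves in Theorem 1 have large mass. We do not decide whether such waves exist for $d=1,2$.

### Idea of the construction

Every traveling wave satisfies $2sE=vP$. For $s=2$, Galilean invariance gives $P=vM/2$, so $E\ge0$. For $s<2$, mass can hop between distant copies of $Q$. A hop through a displacement $x$ carries momentum proportional to $x/|x|^2$ rather than to $x$. A steady current around a non-equilateral triangle therefore transports no mass but has nonzero momentum.

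We realize this triangle as the cross-section of three coaxial rings of ground states with winding phases. The outer ring is under tension and the two inner rings are under compression.

We use Lyapunov–Schmidt reduction with many bumps, as in [WY]; see [DPW] for the fractional setting. Balancing attraction against repulsion in an autonomous equation is an idea from [MPW].

## 2. Interaction kernels

In Sections 2–4, $d\ge3$ and $x=(w,z,x')\in\mathbb C\times\mathbb R\times\mathbb R^{d-3}$. Put
$$A=1+|D|^s,\quad D_z=-i\partial_z,\quad f(u)=|u|^{p-1}u,\quad (u,\tilde u)=\operatorname{Re}\int u\bar{\tilde u}.$$
We seek solutions of
$$Au-vD_zu=f(u), \tag{2.1}$$
which are the critical points of $S_v=E+\frac12M-\frac v2P$.

Let $\alpha=d+s>4$ and $\nu=\min(p-1,1)$, so that $f\in C^{1,\nu}_{\rm loc}$. Since $\alpha(p-1)>2s$, we have $\alpha\nu>1+s$. Fix $\tau,\sigma$ with
$$s<\tau<\sigma<2,\qquad 1+\sigma<\alpha\nu .$$

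We use the following facts from [FLS]. The function $Q$ is radial and decreasing, $Q\asymp\langle x\rangle^{-\alpha}$, and the $L^2$ kernel of $A-pQ^{p-1}$ is spanned by the $\partial_aQ$. The convolution kernel $G$ of $A^{-1}$ is positive, radial and decreasing, with $\int G=1$. The kernel of $A-Q^{p-1}$ is spanned by $Q$, by Perron–Frobenius. Hence the real-linear operator $A-f'(Q)$ has kernel spanned by
$$Y_0=iQ,\qquad Y_a=-\partial_aQ\quad(1\le a\le d).$$

Since $s>1$, we have $\nabla G\in L^1$. For $|x|\ge1$,
$$\begin{aligned}G&=g_1|x|^{-\alpha}+g_2|x|^{-\alpha-s}+O(|x|^{-\alpha-2s}),\\ G*G&=2g_1|x|^{-\alpha}+3g_2|x|^{-\alpha-s}+O(|x|^{-\alpha-2s}),\end{aligned}\tag{2.2}$$
with $g_1>0$ and $g_2\ne0$, and these expansions may be differentiated. To see this, expand the symbols in powers of $|\xi|^s$. Away from the origin, the inverse Fourier transform of $|\xi|^\beta$ is a positive multiple of $|x|^{-d-\beta}/\Gamma(-\beta/2)$. The remainders have $k$-th derivatives $O(|\xi|^{3s-k})$ and are estimated by dyadic decomposition.

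In particular $|\nabla Q|\lesssim\langle x\rangle^{-\alpha}$, and $G*\langle x\rangle^{-\beta}\lesssim\langle x\rangle^{-\beta}$ for $0\le\beta\le\alpha$. Iterating Young's inequality and then this bound gives, for $\phi\in L^2$ or $L^\infty$,
$$|\phi|\lesssim G*\big(Q^{p-1}|\phi|+\langle x\rangle^{-\alpha}\big)\quad\Longrightarrow\quad|\phi|\lesssim\langle x\rangle^{-\alpha}. \tag{2.3}$$

The compact nonnegative operator $Q^{(p-1)/2}A^{-1}Q^{(p-1)/2}$ has a positive integral kernel. It has the positive even eigenfunction $Q^{(p+1)/2}$, with eigenvalue $1$. So its norm on functions odd in $z$ is less than $1$, and
$$\psi=\sum_{k\ge0}(A^{-1}Q^{p-1})^kA^{-1}\partial_zQ$$
converges in $L^2$. It solves $(A-Q^{p-1})\psi=\partial_zQ$, and $|\psi|\lesssim\langle x\rangle^{-\alpha}$ by (2.3). Since $G$ is radially decreasing, $A^{-1}$ preserves the class of functions that are odd in $z$ and nonpositive for $z>0$. Hence $z\psi\le0$.

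Define $K=Q^p*Q$ and $H=2\psi*Q^p-\partial_zQ*Q$.

**Lemma 3.** *There are functions*
$$K_0=\kappa_1|x|^{-\alpha}+\kappa_2|x|^{-\alpha-s},\qquad H_0=\eta_1|x|^{-\alpha}+\eta_2|x|^{-\alpha-s},$$
*with $\kappa_1,\eta_1>0$ and $\kappa_2\neq0$, such that for $|x|\ge1$*
$$|x|^{-1}|K-K_0|+|\nabla(K-K_0)|+|H-\partial_zH_0|\lesssim|x|^{-\alpha-1-\sigma}.$$

*Proof.* Let $h_0=Q^p*Q^p$ and $h_1=(Q^{p-1}\psi)*Q^p$. The equations for $Q$ and $\psi$ give
$$K=G*h_0,\qquad H=\partial_z(G*G)*h_0+2G*h_1 .$$
Both $h_i$ are $O(\langle x\rangle^{-\alpha p})$, and $\alpha p>\alpha+1+\sigma>d+3$. The function $h_0$ is radial. The function $h_1$ is odd in $z$ and even in the other variables.

In each convolution, the region $|y|>|x|/2$, where $y$ is the argument of $h_i$, contributes $O(|x|^{-\alpha p})$. On the complement we use Taylor's formula at $x$. Put $I=\int Q^p$ and $J=\int zQ^{p-1}\psi\le0$. We obtain $K=I^2G+O(|x|^{-\alpha-2})$ and, up to $O(|x|^{-\alpha-1-\sigma})$,
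$$\nabla K=I^2\nabla G,\qquad H=I^2\partial_z(G*G)-2IJ\,\partial_zG .$$
Now (2.2) gives the claim, with $\kappa_i=I^2g_i$ and $\eta_1=2g_1I(I-J)>0$. ∎

## 3. A reduction uniform in the number of bumps

Let $\Omega_{n,L}$ be the set of configurations $X=(x_j,\theta_j)_{j=1}^n$ in $\mathbb R^d\times\mathbb R/2\pi\mathbb Z$ with $|x_j-x_k|>L$ for $j\ne k$. Define
$$W=\sum_{j<k}\cos(\theta_j-\theta_k)K_0(x_j-x_k),\qquad \Pi=\sum_{j\ne k}\sin(\theta_j-\theta_k)\,\partial_zH_0(x_k-x_j).$$
Let $\iota(w,z,x',\theta)=(\bar w,-z,x',-\theta)$.

**Proposition 4.** *Let $L$ be large, $n\ge1$ and $|v|\le L^{-2\alpha}$. There is a $C^1$ map $X\mapsto u_X$ from $\Omega_{n,L}$ to $H^s\cap L^1\cap L^\infty$ such that $\Phi(X)=S_v(u_X)-nS_0(Q)$ has the following properties. The threshold for $L$ and all constants are independent of $n$ and $v$.*

*(a) If $\nabla\Phi(X)=0$, then $u_X$ solves (2.1). The function $\Phi$ is invariant under relabeling, rotations of $w$, common phase shifts, $x'\mapsto-x'$, and $\iota$.*

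*(b) We have $|\Phi+W|\lesssim nL^{-\alpha-\sigma}$ and, for each $j$,*
$$|\partial_{\theta_j}(\Phi+W)|+L|\nabla_{x_j}(\Phi+W)|\lesssim L^{-\alpha-\sigma}.$$

*(c) We have $|P(u_X)-\Pi|\lesssim nL^{-\alpha-1-\sigma}$.*

*Proof.* Put $\varepsilon=L^{-\alpha}$, so that $\varepsilon^{1+\nu}\le L^{-\alpha-1-\sigma}$. Let
$$Q_j=e^{i\theta_j}Q(\cdot-x_j),\quad U=\sum_jQ_j,\quad\omega_j=\langle x-x_j\rangle^{-\alpha},\quad\omega=\sum_j\omega_j,$$
and $B_j=B(x_j,L/2)$. Since $\alpha>d$ and the points are $L$-separated,
$$\omega-\omega_j\lesssim\varepsilon\lesssim\omega_j\ \text{ on }B_j,\qquad\omega\lesssim\varepsilon\ \text{ off }\bigcup_kB_k,\qquad\int_{B_j^c}\omega\,\omega_j\lesssim\varepsilon. \tag{3.1}$$
The error $e_0=f(U)-\sum f(Q_j)$ is $O(\varepsilon\omega^\nu)$ on each $B_j$ and $O(\omega^{1+\nu})$ elsewhere. Hence
$$|e_0|\lesssim\min(\varepsilon,\varepsilon^\nu\omega). \tag{3.2}$$
On $L^1\cap L^\infty$ we use the norm $\|\phi\|_*=\|\phi\|_\infty+\varepsilon^{1-\nu}n^{-1}\|\phi\|_1$. Then $\|e_0\|_*\lesssim\varepsilon$ and $\|U\|_*\lesssim1$.

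Fix a nonzero radial $\chi\ge0$ in $C_c^\infty(B(0,1))$. Let $Z_0$ and $Z_a$ be the real multiples of $i\chi$ and $x_a\chi$ for which $(Z_a,Y_b)=\delta_{ab}$, $0\le a,b\le d$. Define $Z_{j,a}$ and $Y_{j,a}$ by translating by $x_j$ and multiplying by $e^{i\theta_j}$. Write $\partial_{j,0}=\partial_{\theta_j}$, and $\partial_{j,a}$ for the derivatives in $x_j$. Then $\partial_{j,a}U=Y_{j,a}$. We abbreviate $cZ=\sum c_{j,a}Z_{j,a}$ and $|c|=\max|c_{j,a}|$.

**Step 1: the linear problem.** We claim that
$$\phi-G*(f'(U)\phi+cZ)=h,\qquad(\phi,Z_{j,a})=0\ \text{ for all }j,a \tag{3.3}$$
has a unique solution, and that $\|\phi\|_*+|c|\lesssim\|h\|_*$.

Fix $R$ such that $|f'(U)|\le\frac12$ off $\bigcup B(x_j,R)$ for all large $L$. We first prove $\|\phi\|_\infty+|c|\lesssim\|h\|_\infty$. If this fails, there is a sequence with $L\to\infty$, $\|\phi\|_\infty+|c|=1$ and $\|h\|_\infty\to0$. Since $\int G=1$,
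$$\tfrac12\|\phi\|_\infty\le C\max_{j,a}\big(\|\phi\|_{L^\infty(B(x_j,R))}+|c_{j,a}|\big)+o(1).$$
So the maximum stays bounded below. Translate and rotate the phase so that $(x_j,\theta_j)=(0,0)$ for a maximizing $j$. The functions $\phi-h$ are uniformly Lipschitz. A subsequence therefore converges locally uniformly to a nonzero bounded solution $(\phi,c)$ of
$$\phi=G*\Big(f'(Q)\phi+\sum_ac_aZ_a\Big),\qquad(\phi,Z_a)=0 .$$
By (2.3), $\phi\in H^s$. Testing with $Y_a$ gives $c=0$, and nondegeneracy then gives $\phi=0$. This is a contradiction.

Next, (3.3) gives $\frac12\|\phi\|_1\le Cn(\|\phi\|_\infty+|c|)+\|h\|_1$, which completes the estimate. The left sides of (3.3) define a compact perturbation of the identity on $(L^1\cap L^\infty)\times\mathbb R^{n(d+1)}$. So injectivity implies solvability.

**Step 2: the nonlinear problem.** We solve
$$Au-vD_zu-f(u)=cZ,\qquad u=U+\phi,\qquad(\phi,Z_{j,a})=0. \tag{3.4}$$
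This is (3.3) with
$$h=G*\big(e_0+f(U+\phi)-f(U)-f'(U)\phi\big)+vD_zG*(U+\phi).$$
On the ball $\|\phi\|_*\le C\varepsilon$, this expression has Lipschitz constant $O(\varepsilon^\nu)$. The contraction principle gives a unique solution $u=u_X$ there. The implicit function theorem shows that it is $C^1$ in $X$. Moreover
$$\phi=(1-vD_zA^{-1})^{-1}G*\Big(f(u)-\sum_j f(Q_j)+cZ+vD_zU\Big).$$
Therefore
$$\|\phi\|_\infty+\|\nabla\phi\|_\infty+|c|\lesssim\varepsilon,\qquad\|\phi\|_1\lesssim n\varepsilon^\nu. \tag{3.5}$$
The formula $u=(A-vD_z)^{-1}(f(u)+cZ)$ gives $C^1$ dependence in $H^s$. Uniqueness gives the invariances in (a). For $\iota$, note that $u\mapsto\bar u(\bar w,-z,x')$ preserves $P$, and hence $S_v$.

**Step 3: the gradient.** Let $\mathcal L_j=A-f'(Q_j)$ and $r_j=u-Q_j$. Then
$$\mathcal L_jr_j=\sum_{k\ne j}f(Q_k)+cZ+\mathcal E_j, \tag{3.6}$$
where $\mathcal E_j=f(u)-\sum_kf(Q_k)-f'(Q_j)r_j+vD_zu$.

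On $B_j$ we have $|r_j|\lesssim\varepsilon$, so $|\mathcal E_j|\lesssim\varepsilon^{1+\nu}$. Off $B_j$ we have $|f'(Q_j)|\lesssim\varepsilon^\nu$, so (3.2) and (3.5) give $|\mathcal E_j|\lesssim\varepsilon^{1+\nu}+\varepsilon^\nu\omega$. By (3.1),
$$\int|\mathcal E_j|\,\omega_j\lesssim\varepsilon^{1+\nu}. \tag{3.7}$$
Let $W_K$ be $W$ with $K$ in place of $K_0$, so that $W_K=\sum_{j<k}(f(Q_k),Q_j)$. Testing (3.6) with $Y_{j,a}\in\ker\mathcal L_j$ gives
$$c_{j,a}=-\partial_{j,a}W_K+O(\varepsilon^{1+\nu}).$$
Differentiating the orthogonality conditions, we also get
$$\partial_{j,a}\Phi=(cZ,Y_{j,a})-\sum_bc_{j,b}(\partial_{j,a}Z_{j,b},\phi)=c_{j,a}+O(\varepsilon|c|).$$
Thus $\nabla\Phi=0$ forces $c=0$, which proves (a). With Lemma 3, these two formulas also prove the gradient bounds in (b).

**Step 4: the value.** For $0\le t\le1$ we have $\|S_v'(U+t\phi)\|_\infty\lesssim\varepsilon$, by (3.2), (3.4) and (3.5). Hence $S_v(u)=S_0(U)+O(n\varepsilon^{1+\nu})$. By (3.1), pointwise,
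$$\frac{|U|^{p+1}}{p+1}=\sum_j\Big(\frac{|Q_j|^{p+1}}{p+1}+\operatorname{Re}f(Q_j)\overline{(U-Q_j)}\Big)+O(\varepsilon^{1+\nu}\omega).$$
Also $\frac12(AU,U)=\frac n2(AQ,Q)+W_K$. Therefore $\Phi=-W_K+O(n\varepsilon^{1+\nu})$, and Lemma 3 completes (b).

**Step 5: the momentum.** Since $(D_zQ_j,Q_j)=0$,
$$P(u)=2\sum_j(D_zQ_j,r_j)-\sum_{j\ne k}(D_zQ_j,Q_k)+(D_z\phi,\phi).$$
The last term is $O(n\varepsilon^{1+\nu})$ by (3.5).

Let $\psi_j=-ie^{i\theta_j}\psi(\cdot-x_j)$. Then $\mathcal L_j\psi_j=D_zQ_j$. Since $\psi$ is real and odd, $(\psi_j,Z_{j,a})=0$ for every $a$. Testing (3.6) with $\psi_j$ and using (3.7) gives
$$(D_zQ_j,r_j)=\sum_{k\ne j}\sin(\theta_j-\theta_k)(\psi*Q^p)(x_k-x_j)+O(\varepsilon^{1+\nu}).$$
Finally, $(D_zQ_j,Q_k)=\sin(\theta_j-\theta_k)(\partial_zQ*Q)(x_k-x_j)$. The two kernels combine to give $H$, and Lemma 3 proves (c). ∎

## 4. Three rings: proof of Theorem 1

### 4.1. Straight chains

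The *chain of twist* $\Theta$ consists of the points $(j\Theta,0,0)\in\mathbb R^3$, $j\in\mathbb Z$, with phases $j\Theta$. For the pair interaction $\cos(\theta_j-\theta_k)|x_j-x_k|^{-\beta}$, its energy per unit length is
$$T_\beta(\Theta)=\Theta^{-\beta-1}C_\beta(\Theta),\qquad C_\beta(\Theta)=\sum_{k\ge1}k^{-\beta}\cos k\Theta .$$
Given $q$, put $\mathcal T_\beta(\Theta)=T_\beta(\Theta)+2T_\beta(q\Theta)$.

**Lemma 5.** *There are a rational $q>2$ and $\Theta_*\in(5\pi/12,\pi/q)$ with the following properties.*

*(i) $\mathcal T_\alpha$ changes sign at $\Theta_*$, $\mathcal T_{\alpha+s}(\Theta_*)>0$, and $T_\alpha(q\Theta_*)<0$.*

*(ii) Let $\beta=\alpha$ and $\Theta\in\{\Theta_*,q\Theta_*\}$. For any period, the Hessian of the chain energy is nondegenerate on periodic, mean-zero perturbations of the positions and phases.*

*Proof.* We use the bounds $\sum_{k\ge2}k^{-4}<0.09$, $\sum_{k\ge2}k^{-3}<0.21$ and $\sum_{k\ge2}k^{-2}<0.65$. For $\Theta\in[5\pi/12,\pi/2]$ we have
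$$0\le\cos\Theta<0.26,\quad\sin\Theta>0.96,\quad\cos2\Theta<-0.86,\quad\cos3\Theta\le0 .$$

(i) For $q=2$,
$$\Theta^{\beta+1}\mathcal T_\beta(\Theta)=\sum_{k\ge1}c_kk^{-\beta}\cos k\Theta,$$
where $c_k=1$ for odd $k$ and $c_k=2$ for even $k$. For $\beta\ge4$, this sum exceeds $0.25-0.18$ at $5\pi/12$ and is negative at $\pi/2$. On the interval between these points, its $\beta$-derivative is at least
$$2^{1-\beta}\Big(0.86\log2-16\int_3^\infty t^{-4}\log t\,dt\Big)>2^{1-\beta}(0.59-0.29)>0 .$$
Now take a rational $q>2$ close to $2$. By continuity, $\mathcal T_\alpha$ has opposite signs at the ends of $[5\pi/12,\pi/q]$, and $\Theta^s\mathcal T_{\alpha+s}>\mathcal T_\alpha$ on this interval. Since $\mathcal T_\alpha$ is analytic there, it has a zero $\Theta_*$ at which it changes sign. As $q\Theta_*\in(5\pi/6,\pi)$, we have $C_\alpha(q\Theta_*)<-0.77$. This proves (i). For $q$ close to $2$ it also gives
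$$C_\alpha(\Theta_*)=2q^{-\alpha-1}|C_\alpha(q\Theta_*)|>2^{-\alpha-1}. \tag{4.1}$$

(ii) Rescale the spacing to $1$. Consider a Fourier mode of wave number $\kappa\in(0,2\pi)$, with longitudinal, transverse and phase amplitudes $\xi^\parallel,\xi^\perp,\vartheta$. On this mode the Hessian is a positive multiple of
$$\alpha(\alpha+1)\mathfrak a|\xi^\parallel|^2+2\alpha\mathfrak b\operatorname{Re}(\xi^\parallel\bar\vartheta)-\mathfrak c|\vartheta|^2-\alpha\mathfrak a|\xi^\perp|^2,$$
where
$$\mathfrak a=\sum_{k\ge1}\lambda_k\frac{\cos k\Theta}{k^{\alpha}},\qquad\mathfrak b=\sum_{k\ge1}\lambda_k\frac{\sin k\Theta}{k^{\alpha-1}},\qquad\mathfrak c=\sum_{k\ge1}\lambda_k\frac{\cos k\Theta}{k^{\alpha-2}},$$
and $\lambda_k=\sin^2(k\kappa/2)/(k^2\sin^2(\kappa/2))\in[0,1]$, with $\lambda_1=1$. It suffices to show that $\mathfrak a\ne0$ and $(1+1/\alpha)\mathfrak a\mathfrak c+\mathfrak b^2>0$.

At $q\Theta_*$ the cosine is below $-0.86$. So $\mathfrak a,\mathfrak c<0$, and both conditions hold.

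At $\Theta_*$ we have $\mathfrak b>0.75$ and $|\mathfrak a\mathfrak c|<0.35\cdot0.91$, which gives the second condition. Since $\cos2\Theta_*$ and $\cos3\Theta_*$ are nonpositive, (4.1) gives
$$\mathfrak a\ge C_\alpha(\Theta_*)-\sum_{k\ge4}k^{-\alpha}>2^{-\alpha}\big(\tfrac12-\tfrac{16}{81}\big)>0.\qquad∎$$

### 4.2. The configurations

Write $q=b/a$ with positive integers $a,b$, and put $\Lambda=\kappa_2\mathcal T_{\alpha+s}(\Theta_*)\neq0$. Let $N$ be a large integer, let $L=N^{1/\tau}$, and let $|v|\le L^{-2\alpha}$. All limits below are taken as $N\to\infty$, uniformly in $v$.

Since $\mathcal T_\alpha$ changes sign at $\Theta_*$, we can choose an integer $m\asymp N$ such that
$$\Theta_0:=\frac{2\pi m}{bN}\to\Theta_*,\qquad\kappa_1\mathcal T_\alpha(\Theta_0)=-\Big(1+\frac s\alpha\Big)\Lambda L^{-s}+O(N^{-1}). \tag{4.2}$$
Put $\Theta_1=q\Theta_0=2\pi m/(aN)$.

The *ring with data* $(\Theta,R,h,\gamma,\theta)$ and perturbation $\xi_j\in\mathbb R^4$ consists of $2\pi m/\Theta$ points with phases:
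$$x_j=\big((R+\xi_j^1)e^{i(t_j+\xi_j^2)/m},\ h+\xi^3_j,\ 0\big),\qquad\theta_j=t_j+\theta+\xi_j^4,\qquad t_j=\gamma+j\Theta .$$
We call the ring *perfect* if $\xi=0$. We use three rings.

- Ring $0$ has data $(\Theta_0,m,0,0,0)$. Its perturbation is $b$-periodic with mean zero. The component $\xi^1_j$ is even in $j$, and the other components are odd.
- Ring $+$ has data $(\Theta_1,m-\rho,\zeta,\gamma,\pi+\theta)$. Its perturbation is $a$-periodic with mean zero.
- Ring $-$ is the image of ring $+$ under $\iota$.

Finally, we multiply all positions by $\ell\in[0.9L,1.1L]$.

The parameters are $\ell$, $\gamma\in\mathbb R/2\pi m\mathbb Z$, $(\rho,\zeta,\theta)$, and the perturbation $\xi$, which lies in a space of fixed dimension. We will have $\rho,\zeta\asymp\log m$ and $\xi\to0$. Since $0.9\,\Theta_*>1$, the configuration lies in $\Omega_{n,L}$ with $n=(b+2a)N$.

Consider the finite group generated by $\iota$, by $x'\mapsto-x'$, and by the rotation through $2\pi/N$ combined with the phase shift $2\pi m/N$. Our parameters are local coordinates on the manifold of configurations invariant under this group. By Proposition 4(a), $\nabla\Phi$ is tangent to this manifold. So a critical point of $\Phi$ with respect to our parameters gives a solution of (2.1).

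### 4.3. Expansions

For $\beta\in\{\alpha,\alpha+s\}$ let
$$k_\beta(r)=\int_{\mathbb R}\frac{e^{it}\,dt}{(r^2+t^2)^{\beta/2}}=c_\beta r^{-\beta/2}e^{-r}\big(1+O(r^{-1})\big),\qquad c_\beta>0 .$$
This is a multiple of $r^{-(\beta-1)/2}$ times the modified Bessel function of the second kind of order $(\beta-1)/2$. The expansion may be differentiated.

Put $\mathsf g_\beta=-2\beta\Theta_1^2T_\beta(\Theta_1)$. By Lemma 5, $\mathsf g_\alpha$ has a positive limit. Write $k=k_\alpha$, and define $r_m=\log m+O(\log\log m)$ by
$$k(r_m)=\frac{\mathsf g_\alpha}{2\sqrt3\,m}.$$
Let $r=\sqrt{\rho^2+\zeta^2}$, with $\rho>0$. The three distances between the rings are $r$, $r$ and $2\zeta$.

For $\ell=1$, define
$$\mathsf w_\beta=\frac1{2\pi m}\sum_{j<k}\frac{\cos(\theta_j-\theta_k)}{|x_j-x_k|^\beta},\qquad\mathsf p_\beta=\frac1{2\pi m}\sum_{j\ne k}\sin(\theta_j-\theta_k)\,(\partial_z|\cdot|^{-\beta})(x_k-x_j).$$
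For general $\ell$,
$$W=2\pi m\,\ell^{-\alpha}(\kappa_1\mathsf w_\alpha+\kappa_2\ell^{-s}\mathsf w_{\alpha+s}),\qquad\Pi=2\pi m\,\ell^{-\alpha-1}(\eta_1\mathsf p_\alpha+\eta_2\ell^{-s}\mathsf p_{\alpha+s}). \tag{4.3}$$

**Lemma 6.** *There is $\delta>0$ such that the following holds uniformly for $|r-r_m|+|2\zeta-r_m|\lesssim1$, $|\xi|\lesssim m^{-3/4}$, and all $\theta,\gamma$. Put*
$$F_\beta=-\mathsf g_\beta\rho/m-2q\,k_\beta(r)\cos\theta+k_\beta(2\zeta)\cos2\theta .$$
*Then*
$$\mathsf w_\beta=\mathcal T_\beta(\Theta_0)+\Theta_1^{-2}F_\beta+O(m^{-1-\delta}), \tag{4.4}$$
$$\mathsf p_\beta=2\Theta_1^{-2}\Big(2q\,k_\beta'(r)\frac\zeta r\sin\theta-k_\beta'(2\zeta)\sin2\theta\Big)+O(m^{-1-\delta}). \tag{4.5}$$
*Formula (4.4) may be differentiated once in $(\rho,\zeta,\theta)$. Moreover $\nabla_\xi\mathsf w_\beta=O(m^{-3/4})$, and*
$$\nabla_\xi\mathsf w_\alpha=\mathcal H\xi+o(m^{-3/4}) \tag{4.6}$$
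*for a fixed invertible symmetric matrix $\mathcal H$.*

*Proof.* **The field of a perfect ring.** Take a perfect ring of radius $R=m+O(\log m)$, height $h$ and twist $\Theta\in\{\Theta_0,\Theta_1\}$. Let $x=(R'e^{it/m},z,0)$, and suppose that $\Delta=((R-R')^2+(z-h)^2)^{1/2}$ equals $r_m+O(1)$. We claim that
$$\sum_je^{it_j}|x-x_j|^{-\beta}=\Theta^{-1}e^{it}k_\beta(\Delta)+O(m^{-1-\delta}). \tag{4.7}$$

Choose the indices so that $|t_j-t|\le\pi m$. We have
$$|x-x_j|^2=\Delta^2+4RR'\sin^2\frac{t_j-t}{2m}.$$
Replace the last term by $\mu^2(t_j-t)^2$, where $\mu^2=RR'/m^2=1+O(m^{-1}\log m)$, and extend the sum to $j\in\mathbb Z$. The error is
$$O\Big(m^{-2}\sum_j\langle j\rangle^{2-\beta}+m^{1-\beta}\Big)=O(m^{-2}).$$
By Poisson summation, the new sum equals
$$\Theta^{-1}e^{it}\mu^{-\beta}\sum_{l\in\mathbb Z}e^{2\pi il(\gamma-t)/\Theta}\,\varpi_l^{\beta-1}k_\beta(\varpi_l\Delta/\mu),\qquad\varpi_l=|1-2\pi l/\Theta| .$$
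The term $l=0$ gives the main term of (4.7), up to $O(m^{-2}\log^2m)$. Since $q\Theta_*<\pi$, there is $\delta\in(0,\frac12)$ with $\varpi_l\ge1+2\delta$ for all $l\ne0$. These terms sum to $O(m^{-1-\delta})$, which proves (4.7).

The same estimates apply after up to two differentiations in $R,R',h,z,t$. In particular, the field and these derivatives are $O(1/m)$.

**The case $\xi=0$.** The pairs within one perfect ring contribute $(R/m)^{-\beta}(T_\beta(\Theta)+O(m^{-2}))$ to $\mathsf w_\beta$, with an error term independent of $R$. They contribute nothing to $\mathsf p_\beta$. This accounts for $\mathcal T_\beta(\Theta_0)$ and the first term of $F_\beta$.

Now take two distinct rings, with twists $\Theta,\Theta'$, phase parameters $\vartheta,\vartheta'$, heights $h,h'$ and distance $\Delta$. By (4.7), up to $O(m^{-1-\delta})$ they contribute
$$\frac{k_\beta(\Delta)\cos(\vartheta-\vartheta')}{\Theta\Theta'}\ \text{ to }\mathsf w_\beta,\qquad\frac{2k_\beta'(\Delta)\sin(\vartheta-\vartheta')}{\Theta\Theta'}\cdot\frac{h'-h}\Delta\ \text{ to }\mathsf p_\beta .$$
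The phase parameters are $0$ and $\pi\pm\theta$, and the heights are $0$ and $\pm\zeta$. Summing gives (4.4) and (4.5).

**Dependence on $\xi$.** The derivatives of $\mathsf w_\beta$ and $\mathsf p_\beta$ in $(\rho,\zeta,\theta,\xi)$ up to order three are $O(1)$, by absolute summation.

At $\xi=0$, the pairs within one ring contribute nothing to the first $\xi$-derivatives. Indeed, the derivative with respect to $\xi_j$ does not depend on $j$, and $\xi$ has mean zero. The other pairs contribute fields of perfect rings and their derivatives. Hence, at $\xi=0$,
$$|\nabla_\xi\mathsf w_\beta|+|\nabla_\xi\nabla_{\rho,\zeta,\theta}\mathsf w_\beta|+|\nabla_\xi\mathsf p_\beta|\lesssim1/m .$$
By Taylor's formula, a perturbation changes (4.4), its derivatives, and (4.5) by $O(|\xi|/m+|\xi|^2)=O(m^{-3/2})$. It also follows that $\nabla_\xi\mathsf w_\beta=O(m^{-3/4})$.

Finally, consider $\nabla^2_\xi\mathsf w_\alpha$ at $\xi=0$. Pairs from different rings contribute $O(r_m^{1-\alpha})=o(1)$. By dominated convergence, the remaining part tends to a direct sum $\mathcal H$ of positive multiples of the chain Hessians in Lemma 5(ii). For ring $0$, the Hessian is restricted to the fixed space of an orthogonal involution that preserves it, so it stays nondegenerate. This proves (4.6). ∎

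### 4.4. An equilibrium carrying a current

Introduce the coordinates
$$y=(y_1,y_2,y_3)=(r-r_m,\ 2\zeta-r_m,\ \cos\theta).$$
The function $F_\alpha$ is a polynomial in $y_3$, so it is defined for all real $y_3$. We have
$$\rho=\tfrac{\sqrt3}2r_m+\tfrac2{\sqrt3}\big(y_1-\tfrac14y_2\big)+O(r_m^{-1}).$$
Therefore, in $C^3_{\rm loc}$,
$$\frac{F_\alpha}{k(r_m)}+3r_m\ \longrightarrow\ F_\infty(y)=-4y_1+y_2-2qe^{-y_1}y_3+e^{-y_2}(2y_3^2-1).$$
The point $y^\infty=(\log\frac q2,0,1)$ is critical for $F_\infty$, with Hessian
$$\mathcal H'=\begin{pmatrix}-4&0&4\\0&1&-4\\4&-4&4\end{pmatrix},\qquad\det\mathcal H'=32 .$$
So $F_\alpha$ has a critical point $y^m\to y^\infty$. We must check that $y_3^m<1$.

At $y^m$, the equations $\partial_{y_3}F_\alpha=0$ and $\partial_\zeta F_\alpha=0$ (at fixed $\rho$) read
$$qk(r)=2y_3k(2\zeta),\qquad qy_3k'(r)\frac\zeta r=(2y_3^2-1)k'(2\zeta). \tag{4.8}$$
Let $\Xi(r)=-k'(r)/(rk(r))$, so that $(\log\Xi)'=-r^{-1}+O(r^{-2})$. Dividing the two equations, and using $r-2\zeta\to\log(q/2)$, we get
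$$2-y_3^{-2}=\frac{\Xi(r)}{\Xi(2\zeta)}=1-\frac{\log(q/2)+o(1)}{r_m}.$$
Because $q>2$, this gives $y^m_3=\cos\theta_m$ with
$$0<\theta_m<\frac\pi2,\qquad\tan^2\theta_m\sim\frac{\log(q/2)}{\log m}. \tag{4.9}$$
By (4.8), the bracket in (4.5) for $\beta=\alpha$ takes at $y^m$ the positive value
$$-2k'(2\zeta)\frac{\sin^3\theta_m}{\cos\theta_m}\asymp\frac1{m(\log m)^{3/2}}. \tag{4.10}$$

### 4.5. A critical point of $\Phi$

Decrease $\delta$ so that $\delta<\min(s/\tau,\ \sigma/\tau-1)$. Then
$$L^{-s}\lesssim m^{-\delta},\qquad L^{-\sigma}\lesssim m^{-1-\delta},\qquad m^{-1}\log m=o(L^{-s}).$$
Let $\mathcal B$ be the compact set of parameters on which:

- $\ell\in[0.9L,1.1L]$, and $\gamma$ is arbitrary;
- $y-y^m$ lies in the centered cube of half-side $m^{-\delta/2}$ whose axes are eigenvectors of $\mathcal H'$;
- $\xi$ lies in the centered cube of half-side $m^{-3/4}$ whose axes are eigenvectors of $\mathcal H$.

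By (4.9), $\theta=\arccos y_3$ is smooth on $\mathcal B$, with derivative $O(\sqrt{\log m})$.

Put $\Psi=-\ell^\alpha\Phi/(2\pi m\kappa_1)$. Proposition 4(b), (4.3) and Lemma 6 give, on $\mathcal B$,
$$\frac{\Theta_1^2}{k(r_m)}\nabla_y\Psi=\mathcal H'(y-y^m)+o(m^{-\delta/2}),\qquad\nabla_\xi\Psi=\mathcal H\xi+o(m^{-3/4}). \tag{4.11}$$
Put $\mathcal J=-L^{\alpha+s}\Phi/(2\pi m\Lambda)$ and $\lambda=\ell/L$. Using also (4.2), we have uniformly on $\mathcal B$
$$\mathcal J=\lambda^{-\alpha-s}-\Big(1+\frac s\alpha\Big)\lambda^{-\alpha}+o(1).$$
The limit function has a strict global minimum at $\lambda=1$. Hence
$$\max_{\lambda=1}\mathcal J<\min_{\lambda\in\{0.9,\,1.1\}}\mathcal J. \tag{4.12}$$

By (4.11), each coordinate of the two cubes is of one of two kinds. Either $-\nabla\mathcal J$ points strictly outward on both corresponding faces of $\mathcal B$, or it points strictly inward on both. Call the first kind *outgoing*.

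We now use Ważewski's retraction argument. Suppose that $\mathcal J$ has no critical point in $\mathcal B$. After a $C^1$-small change we may assume that $\mathcal J$ is smooth, keeping this property and all the strict inequalities above. Let $\mathcal I$ be the cube of outgoing coordinates, embedded at $\lambda=1$ and $\gamma=0$, with the other cube coordinates zero.

Every negative gradient trajectory starting in $\mathcal I$ leaves $\mathcal B$ in finite time, since $|\nabla\mathcal J|$ is bounded below. By (4.12), it leaves through an outgoing face. By transversality, the exit point depends continuously on the starting point. Its outgoing coordinates define a retraction of $\mathcal I$ onto $\partial\mathcal I$. This contradicts Brouwer's theorem. (If there is no outgoing coordinate, the contradiction is immediate.)

Thus $\Phi$ has a critical point in $\mathcal B$. It gives a solution $u=u_v$ of (2.1).

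### 4.6. Momentum, decay and energy

At the critical point, $y=y^m+O(m^{-\delta/2})$. By (4.5) and (4.10),
$$\mathsf p_\alpha\gtrsim m^{-1}(\log m)^{-3/2},\qquad\mathsf p_{\alpha+s}=O(m^{-1}).$$
Proposition 4(c) and (4.3) now give
$$P(u)\ge L^{-\alpha-1}\big(c(\log m)^{-3/2}-Cm^{-\delta}\big)>0$$
for large $N$. Fix such an $N$, and put $v_0=L^{-2\alpha}$.

Since $u\in H^s\cap L^\infty$, we have $f(u)\in H^1$, and hence $u\in H^{1+s}$. Since $u$ is Lipschitz and integrable, it tends to zero at infinity.

The kernels $\langle x\rangle G$ and $\langle x\rangle\nabla G$ are integrable. Let $w_R=\min(1+|x|,R)$. The equation $u=G*f(u)+vD_zG*u$ gives, uniformly in $R\ge1$,
$$\|w_Ru\|_2\le C\||u|^{p-1}w_Ru\|_2+C|v|\,\|w_Ru\|_2\le\tfrac12\|w_Ru\|_2+C(u).$$
So $xu\in L^2$. Commuting $x$ with (2.1) gives $xu\in H^s$, and hence $x\cdot\nabla u\in L^2$. Pairing (2.1) with $x\cdot\nabla u+\frac d2u$ gives
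$$\frac s2\||D|^{s/2}u\|_2^2-\frac v2P(u)=\frac s{p+1}\|u\|_{p+1}^{p+1}.$$
This is $2sE(u)=vP(u)$. Finally, (2.1) says that $e^{it}u(x-vte_z)$ solves (1.1). Theorem 1 is proved. ∎

## 5. Blow-up on the line: proof of Theorem 2

We use a virial weight whose defect vanishes to order $s$ at the origin and leads to a superlinear differential inequality, as in [ND]. The radial Sobolev inequality used there is not available on the line. We replace it by the sharp Gagliardo–Nirenberg inequality on each half-line, in the spirit of [OT]. This requires a localization with the exact constant.

The notation in this section is independent of Sections 2–4. Let
$$h(x)=\frac{|x|^s}{1+|x|^s},\qquad b(x)=\int_0^xh,\qquad a(x)=x-b(x).$$
Since $s>1$, we have $|a|\lesssim h^{1/s}$.

Write $\delta u=u(x)-u(y)$ and $d\mu=c_s|x-y|^{-1-s}dx\,dy$, where $c_s$ is chosen so that $\iint|\delta u|^2d\mu=\||D|^{s/2}u\|_2^2$. Define the local energy density
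$$e(x)=c_s\int_{1/2<y/x<2}\frac{|\delta u|^2}{|x-y|^{1+s}}\,dy .$$

**Lemma 7.** *For $u\in H^2$, let*
$$B(u)=s\||D|^{s/2}u\|_2^2-2\operatorname{Re}\int\big(au'+\tfrac12a'u\big)\,|D|^s\bar u .$$
*Then $B(u)=s\int he+O(\|u\|_2^2)$.*

*Proof.* By density we may take $u\in C_c^\infty$. Then $B(u)=2\operatorname{Re}\int(bu'+\frac12hu)|D|^s\bar u$. Let $\tilde h=\delta b/(x-y)$ be the mean of $h$ between $x$ and $y$. The term containing $bu'$ equals $\iint(b(x)\partial_x+b(y)\partial_y)|\delta u|^2d\mu$. Integrating it by parts gives
$$B(u)=\iint\Big(k\,|\delta u|^2+\tfrac12\,\delta h\,\delta(|u|^2)\Big)d\mu,\qquad k=(1+s)\tilde h-\frac{h(x)+h(y)}2 .$$

On the region $1/2<y/x<2$, the bound $|h''|\lesssim|x|^{s-2}$ gives
$$k=\tfrac s2(h(x)+h(y))+O(|x|^{s-2}|x-y|^2).$$
So the first term contributes $s\int he+O(\|u\|_2^2)$. The second contributes $O(\|u\|_2^2)$, because
$$\mathrm{p.v.}\int_{1/2<y/x<2}\frac{\delta h}{|x-y|^{1+s}}\,dy=O(1).$$

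On the complement, $|x-y|\ge(|x|+|y|)/3$ and $|k|\lesssim(|x|+|y|)^s$. Expand $|\delta u|^2$. By Hilbert's inequality, the cross term is bounded by
$$C\iint\frac{|u(x)||u(y)|}{|x|+|y|}\,dx\,dy\lesssim\|u\|_2^2 .$$
By symmetry, the remaining terms equal $2\iint|u(x)|^2\big((1+s)\tilde h-h(y)\big)d\mu$ over this region. Now
$$\frac{(1+s)\tilde h-h(y)}{|x-y|^{1+s}}=\partial_y\frac{b(x)-b(y)}{|x-y|^{1+s}} .$$
The $y$-integral therefore reduces to boundary terms at $y=x/2$ and $y=2x$, and these are $O(1)$. ∎

We also need a localization estimate. For $r\ne0$ put $m_r=\int_{1/2<x/r<4}|u|^2$, so that $\int m_r\,dr/|r|=(\log8)\|u\|_2^2$. Let $g$ be supported in $\{1\le x/r\le2\}$, with $|g|+|rg'|\lesssim1$. For every $\eta>0$,
$$\||D|^{s/2}(gu)\|_2^2\le(1+\eta)\int g^2e+C_\eta|r|^{-s}m_r . \tag{5.1}$$
To prove this, write $\delta(gu)=g(x)\delta u+u(y)\delta g$ on the region $1/2<y/x<2$, and use $\int|\delta g|^2|x-y|^{-1-s}dx\lesssim|r|^{-s}$. The complementary region contributes $O(|r|^{-s}\|gu\|_2^2)$.

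*Proof of Theorem 2.* Since $H^{s/2}\subset L^\infty$ and the nonlinearity is $C^3$, the contraction principle gives local well-posedness in $H^{s/2}$, persistence of $H^2$ regularity, and lower semicontinuity of the lifespan. So it suffices to prove the bound for even $H^2$ data of the given mass $M<2M(Q)$. Constants may depend on $s$ and $M$.

Let $\mathcal V(t)=\operatorname{Im}\int a\,\bar uu'$. The equation and Lemma 7 give
$$\mathcal V'=2sE-s\int he+\frac s{s+1}\int h|u|^{2s+2}+O(1). \tag{5.2}$$

Fix $\eta\in(0,1)$ such that
$$\vartheta:=(1+\eta)^{s+2}\Big(\frac M{2M(Q)}\Big)^s<1 .$$
Choose a nonzero smooth $\chi$ with $0\le\chi\le1$, supported in $[1,1+\eta]$, such that
$$\int\chi^2\frac{dt}t\le(1+\eta)\int\chi^{2s+2}\frac{dt}t .$$
Put $\chi_r=\chi(\cdot/r)$. Since $u$ is even, $\|\chi_ru\|_2^2\le M/2$. The sharp Gagliardo–Nirenberg inequality (see [NR]) gives
$$\frac1{s+1}\int|\chi_ru|^{2s+2}\le\Big(\frac M{2M(Q)}\Big)^s\||D|^{s/2}(\chi_ru)\|_2^2 .$$
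Apply (5.1), multiply by $h(r)$, and integrate against $dr/|r|$. We have $h(r)\le|r|^s$, and $h(r)\le h(x)\le(1+\eta)^sh(r)$ on the support of $\chi_r$. We obtain
$$\frac1{s+1}\int h|u|^{2s+2}\le\vartheta\int he+C. \tag{5.3}$$

Next, $\mathcal V$ is a constant multiple of
$$\int\Big(\operatorname{Im}\int a\chi_r\bar u\,(\chi_ru)'\,dx\Big)\frac{dr}{|r|}.$$
The inner integral is at most $\|a\chi_ru\|_{\dot H^{1/2}}\|\chi_ru\|_{\dot H^{1/2}}$ in absolute value. Interpolate between $L^2$ and $\dot H^{s/2}$, and apply (5.1) to $g=\chi_r$ and $g=h(r)^{-1/s}a\chi_r$. This bounds the inner integral by
$$C\Big(\int\chi_r^2he+m_r\Big)^{1/s}m_r^{1-1/s}.$$
Hölder's inequality gives $|\mathcal V|^s\lesssim\int he+1$. Together with (5.2) and (5.3), this yields
$$\mathcal V'\le2sE+C_0-c_0|\mathcal V|^s .$$

The scaling $u\mapsto\lambda^{1/2}u(\lambda^st,\lambda x)$ preserves the mass, and it preserves the product of $|E|$ and the lifespan. So we may assume $2sE=-C_0-1$. Then $\mathcal V'\le-1-c_0|\mathcal V|^s$, and the lifespan is at most
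$$\int_{\mathbb R}\frac{dV}{1+c_0|V|^s},$$
which is finite because $s>1$. ∎
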